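\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\stsys}{stsys}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{innerconjecture}{Conjecture}
\newenvironment{conjecture}[1]
  {\renewcommand\theinnerconjecture{#1}\innerconjecture}{\endinnerconjecture}
\newtheorem{innertheorem}{Theorem}
\newenvironment{maintheorem}[1]
  {\renewcommand\theinnertheorem{#1}\innertheorem}{\endinnertheorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
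\newenvironment{claim}{\par\smallskip\noindent\textbf{Claim.}\itshape}{\par}
\newenvironment{claimproof}{\par\smallskip$\rhd$}{$\lhd$\par\smallskip}

\title[Optical hypersurfaces in higher dimensions]{Isosystolic inequalities for optical hypersurfaces in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if an optical hypersurface in the cotangent bundle of the $3$-torus bounds a volume $V$, its stable systole is at most $\sqrt[3]{V/4}$. The constant is sharp, and the result extends the two-dimensional inequality of \'Alvarez Paiva, Balacheff and Tzanev. On the $n$-torus we obtain the expected bound up to a factor $C\sqrt{\log n}$. We also show that every Finsler metric in dimension at least three has $C^1$-small perturbations that decrease the Holmes--Thompson volume and shorten no homotopy class. As a consequence, the Burago--Ivanov volume comparison for Finsler tori and the conjectured sharp isosystolic inequality for reversible Finsler metrics on $\RP^n$ both fail for every $n\geq3$.
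\end{abstract}

\maketitle

\section{Introduction}

Loewner's theorem states that \emph{a Riemannian $2$-torus of area $\sqrt3/2$ has a non-contractible closed geodesic of length at most $1$}. \'Alvarez Paiva, Balacheff and Tzanev found its sharp counterpart for Finsler metrics that need not be reversible: \emph{an optical hypersurface in $T^*\T^2$ that bounds a volume $V$ has a periodic characteristic of action at most $\sqrt{V/3}$} \cite[Theorem~IV]{ABT}. Here and below, volumes in the cotangent bundle of an $n$-manifold are computed with $\omega^n$.

Their proof has two parts. A theorem of Burago and Ivanov \cite{BI02} shows that replacing the metric by its stable norm does not increase the volume, and a dual form of Minkowski's theorem then settles the flat case. The flat case is now understood in all dimensions, with the constant $n+1$ predicted in \cite[Conjecture~I]{ABT}. It follows for $n=3$ from work of Aliev \cite{Aliev}, and Lian and Xue \cite{LX} have derived it for all $n$ from the symmetric Mahler inequality announced in \cite{OpenAI}. This paper is about tori that are not flat.

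Let $\|\cdot\|_\st$ be the stable norm of an optical hypersurface in $T^*\T^n$. Its minimum on the non-zero integer classes is the \emph{stable systole}, denoted by $\stsys$. For $n=2$ this is the least action of a non-contractible periodic characteristic. The theorem of \cite{ABT} and the flat case are thus both contained in the following statement.

\begin{conjecture}{A}\label{conj:A}
An optical hypersurface in $T^*\T^n$ that bounds a volume $V$ satisfies $\stsys\leq\sqrt[n]{V/(n+1)}$.
\end{conjecture}

We prove the three-dimensional case and an asymptotic version. In the second statement, $\widehat V$ is the volume for the flat metric defined by the stable norm.

\begin{maintheorem}{I}\label{thm:I}
If an optical hypersurface in $T^*\T^3$ bounds a volume $V$, there is a non-zero class $\gamma\in\Z^3$ with
$$\|\gamma\|_\st+\|-\gamma\|_\st\leq2\sqrt[3]{V/4}.$$
In particular $\stsys\leq\sqrt[3]{V/4}$, and the constant $4$ is optimal.
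\end{maintheorem}

\begin{maintheorem}{II}\label{thm:II}
There is an absolute constant $C$ such that every optical hypersurface in $T^*\T^n$, $n\geq2$, satisfies
$$\widehat V\leq\big(C\sqrt{\log n}\big)^nV\qquad\text{and}\qquad\stsys\leq C\sqrt{\log n}\,\sqrt[n]{V}.$$
\end{maintheorem}

Comparison with ellipsoids gives $\sqrt n$ in place of $\sqrt{\log n}$. In terms of dynamics, Theorem~\ref{thm:I} provides a class $\gamma\neq0$ and periodic characteristics $c_j$ in the classes $j\gamma$ such that $\lim\mathrm{action}(c_j)/j\leq\sqrt[3]{V/4}$.

Conjecture~\ref{conj:A} would follow from the flat case if the inequality $\widehat V\leq V$ of Burago and Ivanov held in all dimensions. Whether it does has been open since \cite{BI02}; see \cite{Ivanov10}. The main construction of this paper shows that it does not.

\begin{maintheorem}{III}\label{thm:III}
Let $(M,F)$ be a closed Finsler manifold of dimension $n\geq3$ and let $U\subset M$ be open and non-empty. There are Finsler metrics $F'$, arbitrarily $C^1$-close to $F$, equal to $F$ outside $U$, and reversible if $F$ is, with the following properties:
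\begin{enumerate}
\item $V(F')<V(F)$;
\item in every free homotopy class of loops, and in every homotopy class of paths with fixed endpoints outside $U$, the least $F'$-length is at least the least $F$-length.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}{IV}\label{thm:IV}
For every $n\geq3$ there is a reversible optical hypersurface in $T^*\T^n$ with $V<\widehat V$. There is also a reversible Finsler metric on the $n$-ball whose boundary distances are at least the Euclidean ones and whose Holmes--Thompson volume is less than the Euclidean volume.
\end{maintheorem}

This answers in the negative the Finsler version of the minimal filling question \cite{Ivanov10}. By contrast, Ivanov \cite{Ivanov13} proved that volume is monotone in the boundary distances among metrics that are $C^\infty$-close to a simple one.

Theorem~\ref{thm:III} also decides the other conjecture stated in \cite{ABT}.

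\begin{conjecture}{B}[{\cite[Conjecture~II]{ABT}}]\label{conj:B}
A reversible optical hypersurface in $T^*\RP^n$ that bounds a volume $V$ has a periodic characteristic of action at most $\sqrt[n]V/2$, and one with non-contractible projection can be found.
\end{conjecture}

This is true for $n=2$ \cite{Ivanov11} and in a $C^3$-neighborhood of the round metric \cite{AB}, and it implies the symmetric Mahler inequality \cite[Theorem~VII]{ABT}.

\begin{maintheorem}{V}\label{thm:V}
Conjecture~\ref{conj:B} is false for every $n\geq3$. There are reversible optical hypersurfaces in $T^*\RP^n$, arbitrarily $C^1$-close to the round one, all of whose periodic characteristics have action greater than $\sqrt[n]V/2$.
\end{maintheorem}

We do not settle Conjecture~\ref{conj:A} for $n\geq4$. Moreover, for $n\geq3$ the stable systole can be smaller than the length of every non-contractible loop, so Theorems~\ref{thm:I} and~\ref{thm:II} do not produce a single short characteristic. That stronger problem remains open.

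\medskip\noindent\textbf{Plan of the paper.}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Theorems~\ref{thm:I} and~\ref{thm:II} are proved in Section~\ref{sec:stable}. Section~\ref{sec:model} constructs a perturbation of the free particle, starting from an elementary problem on quadrilaterals. In Section~\ref{sec:systolic} we insert this perturbation in a Finsler manifold and prove Theorems~\ref{thm:III}, \ref{thm:IV} and~\ref{thm:V}. The last two sections are independent of Section~\ref{sec:stable}.

\section{A compendium of Finsler and convex geometry}\label{sec:prelim}

\subsection{Optical hypersurfaces}
We write $|K|$ for the volume of a convex body and $h_K$ for its support function. A smooth hypersurface in $T^*M$ is \emph{optical} if in each fiber it is the quadratically convex boundary of a body $K_x$ with the origin in its interior. The formula $F(x,v)=h_{K_x}(v)$ identifies optical hypersurfaces with Finsler metrics. Periodic characteristics correspond to closed geodesics, and action corresponds to length. The enclosed volume
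$$V=V(F)=n!\int_M|K_x|\,dx$$
is a dimensional constant times the Holmes--Thompson volume. Convergence of Finsler metrics is understood locally uniformly off the zero section.

\subsection{The stable norm}
On $\T^n=\R^n/\Z^n$, let $l(\gamma)$ be the least length of a loop in the class $\gamma\in\Z^n$. The stable norm is determined by $\|\gamma\|_\st=\lim_{j\to\infty}l(j\gamma)/j$. It is the support function of the convex body $\widehat K\subset H^1(\T^n;\R)=\R^n$ defined as the closure of the set of classes of smooth closed $1$-forms $\eta$ with $\eta(x)\in K_x$ for all $x$. See \cite[Chapter~4]{Gromov} and \cite[\S4.2]{ABT}. Thus $\widehat V=n!\,|\widehat K|$, and the asymptotic theorem of \cite{ABT} takes the following form.

\begin{theorem}[{\cite[Theorem~II]{ABT}}]\label{flat}
$\widehat V\geq(\pi/4)^n\stsys^n$.
\end{theorem}

\subsection{Two affine invariants}
Let $G$ be a standard Gaussian vector in $\R^n$. For a convex body $K$ we set
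$$r(K)=\min_{T\in SL_n}\max_{|u|=1}\big(h_K(Tu)+h_K(-Tu)\big),\qquad W(K)=\min_{T\in SL_n}\E\,h_K(TG).$$
These are the least diameter and the least Gaussian mean width of a volume-preserving linear image of $K$.

\begin{theorem}[Aliev {\cite[Theorem~1.1]{Aliev}}]\label{aliev}
Every convex body $K\subset\R^3$ satisfies $|K|\geq\frac{\sqrt2}{12}\,r(K)^3$.
\end{theorem}

\begin{theorem}\label{urysohn}
There are absolute constants $c,C>0$ such that every convex body $K\subset\R^n$, $n\geq2$, satisfies
$$c\,n\,|K|^{1/n}\leq W(K)\leq C\,n\sqrt{\log n}\,|K|^{1/n}.$$
\end{theorem}

The lower bound is Urysohn's inequality. The upper bound is proved in the recent preprints \cite{Bizeul,PP}. With $\log n$ in place of $\sqrt{\log n}$ it is a classical result of Figiel, Tomczak-Jaegermann and Pisier \cite{Pisier}, and that version gives Theorem~\ref{thm:II} with $\log n$.

\section{Results on the stable norm}\label{sec:stable}

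\subsection{Invariants that decrease under homogenization}
The next lemma adapts the determinant argument that Burago and Ivanov used for Riemannian tori \cite{BI95}.

\begin{lemma}\label{linearization}
Let $u$ be an integrable random vector in $\R^n$, and let $a$ be a random point of $\widehat K$ on the same probability space. Then
$$\big|\det\E(ua^{\top})\big|\leq\int_{\T^n}\Big(\frac1n\inf_{T\in SL_n}\max_{O\in O(n)}\E\,h_{K_x}(TOu)\Big)^n dx.$$
\end{lemma}

\begin{proof}
By approximation, we may assume that $a$ takes finitely many values and is the class of a random closed form $\eta$ with $\eta(x)\in K_x$. The rows of the matrix $N(x)=\E(u\,\eta(x)^\top)$ are closed forms, and their classes are the rows of $\E(ua^\top)$. Integrating their wedge product gives $\int\det N\,dx=\det\E(ua^\top)$.

Given $x$ and $T\in SL_n$, choose $O\in O(n)$ so that $ON(x)T$ is symmetric and positive semidefinite. The arithmetic-geometric mean inequality yields
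$$n\,|\det N(x)|^{1/n}\leq\tr(ON(x)T)=\E\big(\eta(x)\cdot TOu\big)\leq\E\,h_{K_x}(TOu).\qedhere$$
\end{proof}

\begin{proposition}\label{monotone}
Every optical hypersurface in $T^*\T^n$ satisfies
$$r(\widehat K)^n\leq\int_{\T^n}r(K_x)^n\,dx\qquad\text{and}\qquad W(\widehat K)^n\leq\int_{\T^n}W(K_x)^n\,dx.$$
\end{proposition}

\begin{proof}
Choose $T_0\in SL_n$ so that the smallest ellipsoid containing $T_0^\top(\widehat K-\widehat K)$ is a ball. Its radius $\rho$ is at least $r(\widehat K)$. By John's theorem there are unit vectors $e_j$, weights $c_j>0$ and points $a_j,b_j\in\widehat K$ such that
$$\rho\,e_j=T_0^\top(a_j-b_j),\qquad\sum c_je_je_j^\top=I,\qquad\sum c_j=n.$$
Let $(u,a)$ take each of the values $(e_j,a_j)$ and $(-e_j,b_j)$ with probability $c_j/2n$. Then $\E(ua^\top)=(\rho/2n)T_0^{-1}$. If $T$ realizes $r(K_x)$, then $\E\,h_{K_x}(TOu)\leq r(K_x)/2$ for every $O$. Lemma~\ref{linearization} gives the first inequality.

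Now let $T_0$ realize $W(\widehat K)$, and put $Q=T_0^\top\widehat K$. For every trace-free matrix $B$, the derivative of $\E\,h_Q(e^{sB}G)$ vanishes at $s=0$. Hence $\E(G\,\nabla h_Q(G)^\top)$ is a multiple of $I$, and by Euler's relation its trace is $W(\widehat K)$. Apply Lemma~\ref{linearization} to $u=G$ and $a=(T_0^\top)^{-1}\nabla h_Q(G)$, and use the rotation invariance of $G$.
\end{proof}

\subsection{The three-dimensional torus}
\begin{proof}[Proof of Theorem~\ref{thm:I}]
Theorem~\ref{aliev} and Proposition~\ref{monotone} give
$$V=6\int_{\T^3}|K_x|\,dx\geq\frac1{\sqrt2}\int_{\T^3}r(K_x)^3\,dx\geq\frac{r(\widehat K)^3}{\sqrt2}.$$
We finish as Aliev does in the flat case. Let $T$ realize $r(\widehat K)$. By Gauss's theorem on lattice packings of balls, a lattice of covolume one in $\R^3$ has a non-zero vector of length at most $2^{1/6}$. So $|T^{-1}\gamma|\leq2^{1/6}$ for some non-zero $\gamma\in\Z^3$, and
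$$\|\gamma\|_\st+\|-\gamma\|_\st\leq2^{1/6}\,r(\widehat K)\leq(2V)^{1/3}=2\sqrt[3]{V/4}.$$

The simplex with vertices $(1,0,0)$, $(0,1,0)$, $(0,0,1)$ and $(-1,-1,-1)$ has volume $4/6$, and its support function is at least $1$ on $\Z^3\setminus\{0\}$. Approximating it from outside by quadratically convex bodies gives flat metrics with $\stsys\geq1$ and $V\to4$.
\end{proof}

In the plane, the same argument with Behrend's inequality $|K|\geq\frac{\sqrt3}4r(K)^2$ \cite{Behrend} gives a proof of \cite[Theorem~IV]{ABT} that does not use \cite{BI02}.

\subsection{Tori of large dimension}
\begin{proof}[Proof of Theorem~\ref{thm:II}]
By Theorem~\ref{urysohn} and Proposition~\ref{monotone},
$$(cn)^n|\widehat K|\leq W(\widehat K)^n\leq\int_{\T^n}W(K_x)^n\,dx\leq\big(Cn\sqrt{\log n}\big)^n\int_{\T^n}|K_x|\,dx.$$
This is the first inequality. The second follows from it and Theorem~\ref{flat}.
\end{proof}

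\section{Results in the calculus of variations}\label{sec:model}

In this section $k\geq2$, and we consider smooth Hamiltonians $H(t,x,p)$ on $[0,1]\times\R^k\times\R^k$ with $\partial_p^2H>0$. The action of a path is the integral of the Lagrangian $L=\sup_p(p\cdot\dot x-H)$. We write $S_H(x,x')$ for the infimum of the action over paths from $x$ to $x'$.

A Hamiltonian $H_0$ that is a quadratic form in $(x,p)$ is \emph{disconjugate} if its action is positive on non-zero paths with both endpoints at the origin. The action is then coercive on paths with fixed endpoints. So for $H_0$ and its compactly supported perturbations, minimizers exist and are projections of orbits. The basic example is the free particle $H_*=|p|^2/2$, for which $S_{H_*}(x,x')=|x'-x|^2/2$.

\begin{definition}
A \emph{saving} for a disconjugate Hamiltonian $H_0$ is a smooth function $h$, compactly supported in $(0,1)\times\R^{2k}$, such that
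$$\text{(a) }\ \partial_p^2(H_0+h)>0,\qquad\text{(b) }\ S_{H_0+h}\geq S_{H_0},\qquad\text{(c) }\int h\,dt\,dx\,dp>0.$$
\end{definition}

In Section~\ref{sec:systolic}, condition (b) will control lengths and condition (c) will decrease the volume.

\begin{theorem}\label{saving}
For $k\geq2$, the free particle admits a saving.
\end{theorem}

The integral in (c) is a Calabi invariant. Comparing this invariant with actions is the method of Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS}; the difficulty here is to respect the convexity condition (a). Our starting point is a discrete form of Clarke's dual action principle \cite{Clarke}. It was motivated by the polygonal counterexample of Haim-Kislev and Ostrover to Viterbo's conjecture \cite{HKO}, although we do not use their example.

\subsection{A problem on quadrilaterals}
Put
$$v_1=(-1,-1),\quad v_2=(1,0),\quad v_3=(-1,1),\quad v_4=(0,1),$$
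and $(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(3,1,3,1)$. For $w\in\R^4$, the polygonal path with sides $w_iv_i$ has displacement $d(w)=\sum w_iv_i$ and signed area
\begin{align*}
A(w)&=\tfrac12\sum_{i<j}w_iw_j\det(v_i,v_j)\\
&=\tfrac12(w_1w_2-2w_1w_3-w_1w_4+w_2w_3+w_2w_4-w_3w_4).
\end{align*}
The closed paths form the plane $E=\ker d=\{(a,a+b,b,a-b):a,b\in\R\}$. Define
$$q(w)=\tfrac12\sum\kappa_iw_i^2-5A(w).$$
At $e=(a,a+b,b,a-b)$, the gradient of $q$ is
$$(3a,\ b-4a,\ 5a-2b,\ a-b)=(\theta(e)\cdot v_i)_i,\qquad\text{where }\theta(e)=(b-4a,a-b).$$
It follows that $q$ vanishes on $E$ and that
\begin{equation}\label{shift}
q(w+e)=q(w)+\theta(e)\cdot d(w)\qquad(w\in\R^4,\ e\in E).
\end{equation}
Note that $\theta:E\to\R^2$ is an isomorphism.

\begin{lemma}\label{quadrilateral}
There are smooth periodic functions $u_1,\dots,u_4$ with $\kappa_i+u_i''>0$, and constants $m,C_1>0$, such that the following hold.
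\begin{enumerate}
\item For every $w\in\R^4$ there is $e\in E$ with $|e|\leq C_1$ and
$$q(w)+\sum u_i(w_i)\geq q(w+e)+m.$$
\item The Legendre transform of $f_i(w)=\kappa_iw^2/2+u_i(w)$ has the form $f_i^*(s)=s^2/(2\kappa_i)+g_i(s)$ with $g_i$ periodic, and the sum $\bar g$ of the mean values of the $g_i$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_1=P_3=6\Z\pm1$ and $P_2=P_4=6\Z+3$. Between consecutive points $\alpha<\alpha'$ of $P_i$, set $U_i(w)=(w-\alpha)(\alpha'-w)/2$. Then $w^2/2+U_i(w)$ is the piecewise linear interpolation of $w^2/2$ on $P_i$, and is therefore convex. We first take $u_i=\kappa_iU_i$, which gives
$$g_i(s)=-\tfrac12\kappa_i\dist(s/\kappa_i,P_i)^2.$$
The integral of $\frac12\dist(\cdot,P_i)^2$ over a gap of length $\lambda$ is $\lambda^3/24$. Its mean is thus $(8+64)/144=1/2$ for $P_1$, and $216/144=3/2$ for $P_2$. Hence
$$\bar g=-2\cdot3\cdot\tfrac12-2\cdot\tfrac32=-6.$$

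On $E$ we have
$$\sum u_i(e_i)=3U_1(a)+3U_1(b)+U_2(a+b)+U_2(a-b).$$
The lines $a\in P_1$, $b\in P_1$ and $a\pm b\in P_2$ cut the plane into bounded polygons, and this function is concave on each of them. So its minimum is attained at a vertex. The function and the lines are invariant under translations by $6\Z^2$, changes of sign, and the exchange of $a$ and $b$. Up to these symmetries the vertices are $(1,1)$, $(3,0)$ and $(2,1)$, and the values there are
$$0+0+\tfrac52+\tfrac92=7,\qquad6+\tfrac32+0+0=\tfrac{15}2,\qquad\tfrac92+0+0+4=\tfrac{17}2.$$
The minimum is $7$, which exceeds $6$.

Subtract $13/8$ from each $u_i$. The minimum on $E$ and the sum $\bar g$ both become $1/2$. Next, mollify the $u_i$ slightly and multiply them by a constant slightly less than $1$. They become smooth, with $\kappa_i+u_i''>0$. They change by a uniformly small amount, and therefore so do the $g_i$. Thus (2) holds, and $\sum u_i(e_i)\geq m>0$ on $E$.

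Since the $u_i$ are Lipschitz, there is $C_0$ such that $\sum u_i(w_i)\geq m-C_0|d(w)|$ on $\R^4$. To obtain (1), apply \eqref{shift} with $\theta(e)=-C_0\,d(w)/|d(w)|$, or with $e=0$ if $d(w)=0$.
\end{proof}

\subsection{A saving for a magnetic system}
The area term in $q$ is the action of a constant magnetic field in the plane. This is where the hypothesis $k\geq2$ is used.

\begin{proposition}\label{magnetic}
Some disconjugate Hamiltonian admits a saving.
\end{proposition}

\begin{proof}
Let $R$ be a large parameter, and put
$$\delta=R^{-3/2},\qquad\sigma=R^{-5/4},\qquad B=5(1-\sigma).$$
All constants below, including implied ones, are independent of $R$. Choose smooth functions $\beta_i(t)\geq0$ of integral $1$, with $\supp\beta_i\subset(\frac{i-1}4,\frac i4)$, and put $\beta=\sum\beta_i$. Write $x=(z,x'')$ and $p=(p',p'')$ in $\R^2\times\R^{k-2}$. Let $\xi=p'+\frac B2Jz$, where $Jz\cdot\dot z=\det(z,\dot z)$. We define
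$$H_0=\sum\beta_i\frac{(\xi\cdot v_i)^2}{2\kappa_i}+\frac\delta2|\xi|^2+\frac12|p''|^2,\qquad g=\sum\beta_i\,g_i(\xi\cdot v_i),$$
and $H^\flat=H_0+g$.

The Lagrangian $L^\flat$ of $H^\flat$ is the minimum of
\begin{equation}\label{lagrangian}
\sum\beta_if_i(w)+\frac{|y|^2}{2\delta}-\frac B2\det(z,\dot z)+\frac12|\dot x''|^2
\end{equation}
over all decompositions $\dot z=\sum\beta_i\,w\,v_i+y$ with $w\in\R$ and $y\in\R^2$. For $t\in\supp\beta_i$ the minimum is attained at $w=(f_i^*)'(\xi\cdot v_i)$ and $y=\delta\xi$, where $\xi$ comes from the momentum of the path; elsewhere $w$ plays no role. The Lagrangian $L_0$ of $H_0$ has the same description, with $\kappa_iw^2/2$ in place of $f_i(w)$.

For a decomposition $(w(t),y(t))$ along a path, set
$$\bar w_i=\int\beta_iw,\qquad\|w\|^2=\int\beta w^2,\qquad\|y\|^2=\int|y|^2.$$
We identify a vector of $\R^4$ with the function equal to its $i$-th coordinate on $\supp\beta_i$. Expanding $\frac12\iint_{s<t}\det(\dot z(s),\dot z(t))\,ds\,dt$ gives
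\begin{equation}\label{area}
\frac12\int\det(z,\dot z)\,dt=\frac12\det(z(0),z(1))+A(\bar w)+\mathsf b(w,y)+\mathsf a(y).
\end{equation}
Here $\mathsf b$ is bilinear, $|\mathsf b(w,y)|\leq C\|w\|\|y\|$, and $|\mathsf a(y)|\leq\|y\|^2$.

\begin{claim}
For large $R$, the Hamiltonian $H_0$ is disconjugate.
\end{claim}

\begin{claimproof}
If both endpoints are at the origin, then $|d(\bar w)|\leq\|y\|$. Since $q$ vanishes on $E$, this gives $|q(\bar w)|\leq C\|w\|\|y\|$. By Jensen's inequality,
$$\frac12\sum\kappa_i\int\beta_iw^2-BA(\bar w)\geq\frac\sigma2\|w\|^2+(1-\sigma)q(\bar w).$$
So the $z$-part of the action is at least
$$\frac\sigma2\|w\|^2+\frac1{2\delta}\|y\|^2-C\|w\|\|y\|-C\|y\|^2.$$
This form is positive definite for large $R$, because $\sigma/\delta\to\infty$. The $x''$-part is clearly positive definite.
\end{claimproof}

\begin{claim}
Consider a path whose optimal decomposition for $L^\flat$ satisfies $\|w\|=O(R)$ and $\|y\|=O(\delta R)$. For large $R$, its $L^\flat$-action is at least the value of $S_{H_0}$ at its endpoints.
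\end{claim}

\begin{claimproof}
Let $e\in E$ be given by Lemma~\ref{quadrilateral}(1) for the vector $\bar w$. Form a second path with the same initial point, the same $x''$ and the same $y$, but with $w$ replaced by $\bar w+e$. It has the same final point, because $d(e)=0$. The $f_i$ are uniformly convex, so
$$\sum\int\beta_if_i(w)\geq\sum f_i(\bar w_i)+c\|w-\bar w\|^2.$$
By \eqref{lagrangian} and \eqref{area}, the $L^\flat$-action of the first path minus the $L_0$-action of the second is at least
\begin{multline*}
\Big[q(\bar w)+\sum u_i(\bar w_i)-q(\bar w+e)\Big]+5\sigma\big[A(\bar w)-A(\bar w+e)\big]\\
+\Big[c\|w-\bar w\|^2-B\,\mathsf b(w-\bar w-e,y)\Big].
\end{multline*}
The first term is at least $m$. The second is $O(\sigma R)$, since $e$ is bounded. The third is at least $-C(\|y\|+\|y\|^2)$. The total is at least $m-O(R^{-1/4})$, which is positive for large $R$.
\end{claimproof}

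It remains to cut off $g$. Let $C_2=\max_i\sup|g_i|$. Fix $\eta>0$ and smooth compactly supported functions $\chi_1,\chi_2:\R^{2k}\to[0,1]$ such that $\chi_1$ is supported in the unit ball, $\chi_2=1$ on the ball of radius $1+2\eta$, and
\begin{equation}\label{shell}
\bar g\int\chi_1>4C_2\int(\chi_2-\chi_1).
\end{equation}
This is achieved by taking both functions close in $L^1$ to the indicator of the unit ball.

The flow $\Phi_t$ of $H_0$ is linear and preserves volume, and $\Phi_t^{\pm1}$ is bounded independently of $R$. With $Y=\Phi_t^{-1}(x,p)/R$, define
$$h=\chi_1(Y)\,g-C_2\,\beta(t)\big(\chi_2(Y)-\chi_1(Y)\big).$$
Then $h\leq0$ where $\chi_1(Y)=0$, and $h\leq g$ where $\chi_2(Y)=1$. We check that $h$ is a saving for large $R$.

\smallskip\noindent\emph{Condition} (a).
At a given time at most one $\beta_i$ is non-zero, and
$$\kappa_i^{-1}+\chi_1g_i''\geq\min\big(\kappa_i^{-1},(f_i^*)''\big)\geq c>0.$$
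On a unit vector $\nu=(\nu',\nu'')$, the Hessian $\partial_p^2(H_0+h)$ is therefore at least
$$c\beta_i(v_i\cdot\nu')^2+\delta-\frac CR\,\beta_i|v_i\cdot\nu'|-\frac C{R^2}\geq\delta-\frac{C'}{R^2}>0.$$

\smallskip\noindent\emph{Condition} (b).
Let $x(t)$ be a minimizer for $H_0+h$, with momentum $p(t)$, and let $L$ be the Lagrangian of $H_0+h$. The gradient of $h$ is bounded independently of $R$. So along the orbit, $Y$ stays within $O(1/R)$ of its initial value $Y_0$.

Let $p^0(t)$ and $p^\flat(t)$ be the momenta that $H_0$ and $H^\flat$ assign to $(x,\dot x)$. The matrix $\Lambda_0=\partial_p^2H_0$ satisfies $\|\Lambda_0^{-1}\|\leq1/\delta$ and $\Lambda_0^{-1}(\beta_iv_i)=O(1)$. Moreover,
$$\Lambda_0(p^0-p)=\partial_ph=O(1)\,\beta_iv_i+O(1/R),\qquad\Lambda_0(p^0-p^\flat)=\partial_pg=O(1)\,\beta_iv_i.$$
Thus $p^0-p$ and $p^\flat-p$ are $O(R^{1/2})$. It follows that the values of $Y$ at $(x,p^0)$ and at $(x,p^\flat)$ stay within $O(R^{-1/2})$ of $Y_0$. There are two cases.
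\begin{itemize}
\item If $|Y_0|\geq1+\eta$, then $h\leq0$ at $(x,p^0)$. Using $p^0$ in the supremum that defines $L$ gives $L\geq L_0$ along the path, so its action is at least $S_{H_0}$.
\item If $|Y_0|<1+\eta$, then $h\leq g$ at $(x,p^\flat)$, so $L\geq L^\flat$ along the path. In addition $(x,p^\flat)=O(R)$, and the second claim applies.
\end{itemize}

\smallskip\noindent\emph{Condition} (c).
For each $t$ we have $\xi\cdot v_i=R\lambda_{i,t}(Y)$, where $\lambda_{i,t}$ is a linear form whose norm is bounded below uniformly. The difference between $g_i$ and its mean has a bounded primitive, so an integration by parts gives
$$R^{-2k}\int h\,dt\,dx\,dp=\bar g\int\chi_1-4C_2\int(\chi_2-\chi_1)+O(1/R).$$
By \eqref{shell}, this is positive for large $R$.
\end{proof}

\subsection{A saving for the free particle}

\begin{proof}[Proof of Theorem~\ref{saving}]
We first remove the magnetic field by a change of variables. We then deform the free particle, at no cost, so that it contains the resulting system.

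\smallskip\noindent\emph{First step. There is a smooth family of positive definite matrices $\Lambda(t)$, equal to $I$ near $t=0$ and $t=1$ and with $\int_0^1\Lambda=I$, such that $H_\Lambda=\frac12\Lambda(t)p\cdot p$ admits a saving.}

Let $H_0$ be given by Proposition~\ref{magnetic}, and put $\Lambda_0=\partial_p^2H_0$. By Jacobi's theory \cite[Chapter~2]{Coppel}, disconjugacy provides a family of orbits $x=D(t)X$, $p=P(t)x$, with $X\in\R^k$, where $D(t)$ is invertible and $P(t)$ is symmetric on $[0,1]$. After the substitution $x=D(t)X$, the Lagrangian becomes
$$L_0=\tfrac12\Lambda_0^{-1}D\dot X\cdot D\dot X+\frac d{dt}\big(\tfrac12Px\cdot x\big).$$
The corresponding change of phase variables is $(x,p)\mapsto(D^{-1}x,D^\top(p-Px))$. It preserves volume and is affine on fibers, and it changes all actions by the same function of the endpoints. So it transforms a saving for $H_0$ into a saving for $H_\Lambda$, where $\Lambda=D^{-1}\Lambda_0(D^\top)^{-1}$.

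For large $T$, extend $\Lambda$ to a smooth positive definite family on $[-T,T]$ that equals $I$ near the ends and has mean value $I$. The saving is still a saving on the longer interval, as one sees by cutting a path at times $0$ and $1$. An affine change of $t$ and the dilation of $x$ by the factor $\sqrt{2T}$ bring the interval back to $[0,1]$.

\smallskip\noindent\emph{Second step.}
Let $h$ be the saving for $H_\Lambda$ just obtained. Since $\int\Lambda=I$, we have $S_{H_\Lambda}=S_{H_*}$. Let $\mathcal B\subset\R^{2k}$ be an open ball about the origin that contains all orbits of $H_\Lambda+h$ meeting $\supp h$.

For small $\varepsilon>0$, a logarithmic cutoff provides a compactly supported function $\chi(Z)$ of $Z=(x,c)\in\R^{2k}$ such that $0\leq\chi\leq1$, $\chi=1$ on $\mathcal B$, and $|Z|^j|D^j\chi|\leq\varepsilon$ for $j=1,2,3$. For $s\in[0,1]$ put
$$\Gamma(t,c)=\frac12\int_0^t(\Lambda(\tau)-I)c\cdot c\,d\tau,\qquad\varphi_s(t,x,c)=c\cdot x-\frac t2|c|^2-s\chi\Gamma.$$
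Note that $\Gamma$ vanishes for $t$ near $0$ and near $1$.

The map $c\mapsto p=\partial_x\varphi_s$ satisfies $\partial_cp=I+O(\varepsilon)$ and $\partial_c^2p=O(\varepsilon/|Z|)$. It is thus a diffeomorphism of $\R^k$, and we can define $H^s$ by the Hamilton--Jacobi equation
\begin{equation}\label{HJ}
H^s(t,x,\partial_x\varphi_s)=-\partial_t\varphi_s=\tfrac12|c|^2+\tfrac12s\chi\,(\Lambda-I)c\cdot c.
\end{equation}
The $c$-gradient of the right-hand side is $O(|Z|)$, so the chain rule gives
$$\partial_p^2H^s=(1-s\chi)I+s\chi\Lambda+O(\varepsilon)>0.$$
Also $H^0=H_*$, the difference $H^s-H_*$ has compact support in $(0,1)\times\R^{2k}$, and $H^1=H_\Lambda$ on $\mathcal B$.

By \eqref{HJ}, for every fixed $c$ the Lagrangian of $H^1$ along a path is at least $\frac d{dt}\varphi_1(t,x(t),c)$. Integrating and taking $c=x(1)-x(0)$ gives $S_{H^1}\geq S_{H_*}$.

Differentiating \eqref{HJ} in $s$ gives
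$$\partial_sH^s=(\partial_t+\partial_pH^s\cdot\partial_x)(\chi\Gamma),$$
where the derivatives of $\chi\Gamma$ are taken at fixed $c$. By Jacobi's theorem, $c$ is a first integral of $H^s$. So $\partial_sH^s$ is the derivative of a compactly supported function along a volume-preserving flow, and its integral vanishes. Hence $\int(H^1-H_*)=0$.

The function $H^1+h-H_*$ now satisfies (a) and (c) for the free particle. An orbit of $H^1+h$ that misses $\supp h$ is an orbit of $H^1$, and an orbit that meets $\supp h$ is an orbit of $H_\Lambda+h$. In both cases its action is unchanged, and is at least $|x(1)-x(0)|^2/2$. This proves (b).
\end{proof}

\section{Systolic geometry in dimensions three and higher}\label{sec:systolic}

\subsection{Decreasing the volume}
Near a short piece of geodesic, and for directions close to its tangent, every Finsler metric looks like the free particle. We use this to insert a saving.

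\begin{proof}[Proof of Theorem~\ref{thm:III}]
Put $k=n-1$. Let $h$ be given by Theorem~\ref{saving}, and let $L(\tau,X,X')$ be the Lagrangian of $H_*+h$, extended by $|X'|^2/2$ for $\tau\notin[0,1]$. Let $\mathcal S$ be the support of $L-|X'|^2/2$. The solutions $(\tau,X(\tau),X'(\tau))$, $0\leq\tau\leq1$, of the Euler--Lagrange equation of $L$ that meet $\mathcal S$ fill a compact set $\mathcal N$.

Choose a smooth compactly supported function $\psi\geq0$ equal to $1$ near $\mathcal N$, and set
$$\ell=L-\tfrac12|X'|^2+\eta\psi.$$
We fix $\eta>0$ so small that $\frac12|X'|^2+\ell$ has positive definite Hessian in $X'$, and that its Hamiltonian $H_*+h_\eta$ satisfies $\int h_\eta>0$. This is possible because $|h_\eta-h|\leq\eta\max\psi$ and the supports lie in a fixed compact set.

Take coordinates $(t,x)\in\R\times\R^k$ on a small ball in $U$, such that $t\mapsto(t,0)$ is a unit speed geodesic. Write
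$$F(t,x;1,v)=1+L_F(t,x,v),$$
so that $L_F(t,0,0)=0$. Along the geodesic, choose the $x$-directions in the kernel of its momentum, and normalize them at $t=0$. Then $\partial_vL_F(t,0,0)=0$ and $\partial_v^2L_F(0,0,0)=I$. The Euler--Lagrange equation gives $\partial_xL_F(t,0,0)=0$. Therefore, as $\varepsilon\to0$,
\begin{equation}\label{blowup}
\varepsilon^{-4}L_F(\varepsilon\tau,\varepsilon^3X,\varepsilon^2X')\longrightarrow\tfrac12|X'|^2\qquad\text{in }C^\infty_{\mathrm{loc}}.
\end{equation}

For $\dot t>0$ define
$$F_\varepsilon(t,x;\dot t,\dot x)=F(t,x;\dot t,\dot x)+\varepsilon^4\,|\dot t|\;\ell\Big(\frac t\varepsilon,\frac x{\varepsilon^3},\frac{\dot x}{\varepsilon^2\dot t}\Big).$$
If $F$ is reversible, use the same formula for $\dot t<0$. Everywhere else put $F_\varepsilon=F$. By \eqref{blowup}, the Hessian of $v\mapsto F_\varepsilon(t,x;1,v)$ is positive definite on the support of the perturbation when $\varepsilon$ is small. So $F_\varepsilon$ is a Finsler metric. The first derivatives of $F_\varepsilon-F$ are $O(\varepsilon)$, so $F_\varepsilon\to F$ in $C^1$.

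\smallskip\noindent\emph{Volume.}
Near the covector $dt$, the boundary of $K_{(t,x)}$ consists of the covectors
$$\big(1-H_F(t,x,p)\big)\,dt+p\cdot dx,$$
where $H_F$ is the Legendre transform of $L_F$, and $K_{(t,x)}$ lies below this graph. The same holds for $F_\varepsilon$. By \eqref{blowup}, the function
$$\varepsilon^{-4}(H_{F_\varepsilon}-H_F)(\varepsilon\tau,\varepsilon^3X,\varepsilon^2P)$$
is supported in a fixed compact set and converges uniformly to $h_\eta$. The rest of the boundary is unchanged, except for the opposite piece in the reversible case. Thus
$$V(F)-V(F_\varepsilon)=\mu\,n!\,\varepsilon^{5+5k}\Big(\int h_\eta+o(1)\Big)>0,$$
where $\mu=2$ in the reversible case and $\mu=1$ otherwise.

\smallskip\noindent\emph{Lengths.}
Let $\gamma$ be an $F_\varepsilon$-geodesic of least length in one of the classes in the statement. Suppose that $F_\varepsilon(\dot\gamma)<F(\dot\gamma)$ at some time. At that time, $\gamma$ is locally a graph $X(\tau)$ in the rescaled coordinates, and $(\tau,X,X')\in\mathcal S$.

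This graph solves the Euler--Lagrange equation of a Lagrangian that converges in $C^\infty_{\mathrm{loc}}$ to $L+\eta\psi$, and the limit equals $L+\eta$ near $\mathcal N$. We now use continuous dependence of solutions, which is uniform over the compact set $\mathcal S$. For small $\varepsilon$ it shows that $\gamma$ contains an arc that is a graph over all of $0\leq\tau\leq1$ and stays in the region $\psi=1$. With $\Delta=X(1)-X(0)$, the $F_\varepsilon$-length of this arc is
$$\varepsilon+\varepsilon^5\Big(\int_0^1L\,d\tau+\eta+o(1)\Big)\geq\varepsilon+\varepsilon^5\big(\tfrac12|\Delta|^2+\eta+o(1)\big).$$
The straight segment with the same endpoints has $F$-length $\varepsilon+\varepsilon^5(\frac12|\Delta|^2+o(1))$. The error terms are uniform, so the segment is shorter when $\varepsilon$ is small.

On each such arc, $t$ runs monotonically between $0$ and $\varepsilon$, so distinct arcs occupy disjoint parameter intervals. Replace each of them by its segment. On the rest of $\gamma$ we have $F\leq F_\varepsilon$. We obtain a homotopic curve whose $F$-length is at most the $F_\varepsilon$-length of $\gamma$. Hence $F'=F_\varepsilon$ has the required properties for all small $\varepsilon$.
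\end{proof}

In particular, on a closed manifold of dimension $n\geq3$ that is not simply connected, no smooth Finsler metric minimizes the volume among those of given homotopic systole.

\subsection{Tori and fillings}
\begin{proof}[Proof of Theorem~\ref{thm:IV}]
Apply Theorem~\ref{thm:III} to the Euclidean metric $F$ on $\T^n$. The stable norm of $F'$ is at least that of $F$, and so
$$V(F')<V(F)=\widehat V(F)\leq\widehat V(F').$$
For the second statement, take $U$ to be the interior of a small Euclidean ball in $\T^n$. By Theorem~\ref{thm:III}(2), a path in the ball between two boundary points has $F'$-length at least their Euclidean distance. Since $F'=F$ outside the ball, the loss of volume takes place inside it.
\end{proof}

\subsection{Real projective spaces}
\begin{proof}[Proof of Theorem~\ref{thm:V}]
For the round metric $F$ on $\RP^n$ we have $V(F)=(2\pi)^n$, and all geodesics are closed, non-contractible and of prime length $\pi$. Theorem~\ref{thm:III} gives reversible metrics $F_j\to F$ in $C^1$ with $V(F_j)<(2\pi)^n$, for which every non-contractible loop has length at least $\pi$. Since $\pi>\sqrt[n]{V(F_j)}/2$, it suffices to show that for large $j$ no periodic characteristic has action less than $\pi$.

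The dual Hamiltonians converge in $C^1$ off the zero section. Indeed, their first derivatives are determined by the first derivatives of the metric at the maximizing unit vector, which is unique. So the Hamiltonian vector fields converge locally uniformly.

Suppose that infinitely many $F_j$ have a periodic characteristic of action, that is, of period, $T_j<\pi$. A subsequence converges to an orbit of the round flow that closes up at time $T=\lim T_j\leq\pi$. The limiting vector field has no zeros, so $T>0$, and hence $T=\pi$. The limit orbit then projects to a non-contractible loop, and so do the approximating characteristics for large $j$. This contradicts $T_j<\pi$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} A.~Abbondandolo and G.~Benedetti, \emph{On the local systolic optimality of Zoll contact forms}, Geom. Funct. Anal. \textbf{33} (2023), 299--363.

\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~Hryniewicz and P.~Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. \textbf{211} (2018), 687--778.

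\bibitem{Aliev} A.~Aliev, \emph{The exact bound for the reverse isodiametric problem in 3-space}, arXiv:2306.14576.

\bibitem{ABT} J.~C.~\'Alvarez Paiva, F.~Balacheff and K.~Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. \textbf{301} (2016), 934--972.

\bibitem{Behrend} F.~Behrend, \emph{\"Uber einige Affininvarianten konvexer Bereiche}, Math. Ann. \textbf{113} (1937), 713--747.

\bibitem{Bizeul} P.~Bizeul, \emph{Optimal $MM^*$ bounds for convex bodies}, arXiv:2607.29458.

\bibitem{BI95} D.~Burago and S.~Ivanov, \emph{On asymptotic volume of tori}, Geom. Funct. Anal. \textbf{5} (1995), 800--808.

\bibitem{BI02} D.~Burago and S.~Ivanov, \emph{On asymptotic volume of Finsler tori, minimal surfaces in normed spaces, and symplectic filling volume}, Ann. of Math. (2) \textbf{156} (2002), 891--914.

\bibitem{Clarke} F.~H.~Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. \textbf{76} (1979), 186--188.

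\bibitem{Coppel} W.~A.~Coppel, \emph{Disconjugacy}, Lecture Notes in Math. 220, Springer, 1971.

\bibitem{Gromov} M.~Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem{HKO} P.~Haim-Kislev and Y.~Ostrover, \emph{A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

\bibitem{Ivanov10} S.~Ivanov, \emph{Volume comparison via boundary distances}, Proceedings of the ICM 2010; arXiv:1004.2505.

\bibitem{Ivanov11} S.~Ivanov, \emph{Filling minimality of Finslerian 2-discs}, Proc. Steklov Inst. Math. \textbf{273} (2011), 176--190.

\bibitem{Ivanov13} S.~Ivanov, \emph{Local monotonicity of Riemannian and Finsler volume with respect to boundary distances}, Geom. Dedicata \textbf{164} (2013), 83--96.

\bibitem{LX} Y.~Lian and F.~Xue, \emph{A note on consequences of Mahler's inequalities}, arXiv:2610.34396.

\bibitem{OpenAI} OpenAI, \emph{The symmetric Mahler conjecture and its equality cases}, preprint, September 2026, github.com/openai/math.

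\bibitem{PP} G.~Paouris and R.~Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem{Pisier} G.~Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge University Press, 1989.

\end{thebibliography}

\end{document}
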